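\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Negative-Weight Shortest Paths in Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm for single-source shortest paths on directed graphs with arbitrary real edge weights that runs in $O(n^2)$ expected time, which is optimal on dense graphs. This improves the $O(n^{2.5}\log^{4.5}n)$ bound of Li, Li, Rao and Zhang (2025) and the subsequent $n^{2+o(1)}$ bounds. The algorithm reduces the problem to Dijkstra computations on well-separated subgraphs, and executes all of them in $o(n^2)$ total time on a data structure that is built once.
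\end{abstract}

\section{Introduction}

We study single-source shortest paths on a simple directed graph with $n$ vertices, $m$ edges and real edge weights. If the weights are non-negative, Dijkstra's algorithm takes $O(n^2)$ time, and no better bound in terms of $n$ is possible because the input must be read. Negative integer weights can be handled in near-linear time~\cite{BNW,BCF}, with logarithmic factors that remain on dense graphs. For real weights, Fineman~\cite{Fin} was the first to beat the $O(mn)$ time of Bellman-Ford. His $\tilde O(mn^{8/9})$ bound\footnote{$\tilde O(\cdot)$ hides powers of $\log n$.} was refined in~\cite{HJQ1,HJQ2,QT}. Li, Li, Rao and Zhang~\cite{LLRZ} introduced shortcutting and obtained $O(n^{2.5}\log^{4.5}n)$ time. Their method led to $n^{2+o(1)}$ time, in independent work of Li, Li and Zhang~\cite{LLZ} and of Khanna and Song~\cite{KS}, and then to the $m^{1+o(1)}$ time algorithm of Hair, Li, Li and Zhang~\cite{HLLZ}.

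We show that on dense graphs, negative weights cost only a constant factor.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that, given a real-weighted directed graph and a source, either computes all distances from the source or reports that the graph has a negative cycle, in $O(n^2)$ expected time.
\end{theorem}

After the first source, further sources take less time than it takes to read a dense graph.

\begin{theorem}\label{thm:sources}
A real-weighted directed graph without negative cycles can be preprocessed in $O(n^2)$ expected time so that the distances from any given source can be computed in $O(n^2/\log^{1.4}n)$ expected time.
\end{theorem}

We use neither scaling nor fast matrix multiplication. The constants are very large, and a negative cycle is reported but not exhibited. For $m\le n^{2-\Omega(1)}$ the algorithm of~\cite{HLLZ} remains faster, and we leave open whether $O(n^2)$ time is possible deterministically.

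\subsection{Our Techniques}

Like Goldberg~\cite{Gol} and Fineman~\cite{Fin}, we eliminate negative edges in groups by reweighting. Each iteration halves their number. There are about $\log n$ iterations, so we cannot afford even one ordinary run of Dijkstra's algorithm in each.

Our first ingredient is a data structure that runs Dijkstra's algorithm in $O(n^2/\log^{1.4}n)$ time. It classifies the rows of the weight matrix by the differences between a few sampled entries. This builds on Fredman's comparison trick~\cite{Fre}, its geometric use by Chan~\cite{Chan}, and sampling in the style of Clarkson~\cite{Cla}. Cairo, Farina and Rizzi~\cite{CFR} used such geometry to save a logarithmic factor in online $(\max,+)$ products after polynomial preprocessing. We need to save more than a logarithm with only constant preprocessing time per entry. To do so, we sort only the entries that are unusually low for their class, and we apply the construction twice, first to rows and then to columns.

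This alone is not enough, since a recursive algorithm also runs Dijkstra's algorithm on many small subgraphs, where the sample is of no use. The key observation is that the analysis only compares two columns at a time. Hence many runs on disjoint subgraphs together cost as much as one run, provided that every \emph{pair} of them is consistent. We call such a collection a \emph{batch}.

Our second ingredient is a recursion that halves the number of negative edges using $O(\log^{0.1}n)$ batches and some calls on sparser graphs. Consider the ball of negative edges that share a light closed walk with a given one. If many balls stop growing at some radius, they are far apart, and we solve them separately and merge the solutions. Otherwise, a random pivot sorts many edges into classes at different weight scales. Within a class we use a directed low-diameter decomposition and process its parts in topological order, following Bernstein, Nanongkai and Wulff-Nilsen~\cite{BNW}. Each recursive call may move the potential only a short distance, as in steepest descent for discrete convex functions~\cite{Mur}. This keeps different calls consistent.

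\subsection{Preliminaries}

We work on a RAM with $O(\log n)$-bit words. Weights can be added, subtracted, compared, and multiplied or divided by a word in constant time.

A \emph{potential} $y$ reweights each edge to $w_y(u,v)=w(u,v)+y(u)-y(v)$. It is \emph{feasible} for an edge set $X$ if $w_y\ge0$ on $X$. The pointwise maximum of feasible potentials is feasible. The \emph{closure}
\[ \cl_X(z)(v)=\min_u\{z(u)+d_X(u,v)\} \]
is the largest feasible potential below $z$. Given any feasible potential for $X$, one run of Dijkstra's algorithm computes it. Our goal is therefore to find a feasible potential for the whole graph. The only negative-weight algorithm that we use as a black box is the following.

\begin{theorem}[\cite{Fin}]\label{thm:fineman}
A Las Vegas algorithm finds a feasible potential for a real-weighted graph, or reports a negative cycle, in $\tilde O((m+n)n^{8/9})$ expected time.
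\end{theorem}

We write $H+N$ for a union of edge sets. Suppose that a feasible potential for $H$ is known, and call the edges of $N$ \emph{hops}. A \emph{round} relaxes all hops simultaneously and then takes the closure in $H$. Starting from $\cl_H(z)$, $h$ rounds give each vertex $v$ the minimum of $z(u)+w(\omega)$ over all vertices $u$ and all $(u,v)$-walks $\omega$ with at most $h$ hops~\cite{DI}.

We put the graph in a normal form similar to those in~\cite{Fin,LLRZ,HLLZ}. Number the vertices from $1$. For a vertex $u$ whose lightest outgoing edge has weight $c$, add a path $u\to u_1\to u_2\to u_3$ with weights $0,c,0$. Replace each edge $(u,v)$ by an edge $(u_3,v)$ of weight $w(u,v)-c+uv\xi$. Here $\xi>0$ is an infinitesimal, so weights are pairs of reals ordered lexicographically. Call the edges $(u_1,u_2)$ \emph{special} and the edges $(u_3,v)$ \emph{matrix edges}. We write $e^-$ and $e^+$ for the tail and head of $e$. The resulting graph $G$ has the following properties.
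\begin{enumerate}
\item[(G1)] There are $O(n)$ non-matrix edges, and only special edges can be negative. A special edge $e$ is the only edge leaving $e^-$ and the only edge entering $e^+$, and no matrix edge touches these two vertices.
\item[(G2)] No cycle has weight zero, and $G$ has a negative cycle if and only if the input does. A potential that is feasible for the real parts of the weights is feasible for the weights.
\item[(G3)] For $v\ne v'$, the differences $w(u,v)-w(u,v')$ of matrix edges are distinct for distinct $u$. The same holds with tails and heads exchanged.
\end{enumerate}
Distances in the input are the real parts of distances in $G$.

\section{Iterative Elimination of Negative Edges}

The algorithm of this section accesses matrix edges through three operations, each acting on a vertex set $U$.
\begin{itemize}
\item A \emph{pass} computes a closure $D$, given a feasible potential, in a graph on $U$ that has all matrix edges inside $U$ and some other edges of $G$, the latter possibly with changed weights. We also allow the mirror image, which computes the smallest feasible potential $D$ above given labels. The \emph{threshold} of the pass is $\tau(u,v)=D(v)-D(u)$.
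\item A \emph{listing} is given a threshold $\tau(u,v)=D(v)-D(u)+\lambda$ and outputs the matrix edges inside $U$ with $w\le\tau$. Its \emph{size} is the number of these edges.
\item A \emph{solve} computes a closure in a subgraph of $G[U]$ without being given a feasible potential. The matrix edges of the subgraph are either the output of a listing, whose size the solve inherits, or all those inside $U$, in which case its size is $|U|^2$.
\end{itemize}

\begin{definition}
Fix a parameter $p$. A \emph{batch} is a set of operations on disjoint vertex sets such that the sizes sum to at most $n^2/p$, at most $p$ of the operations are passes or listings, and any two of these, on sets $U,U'$ with thresholds $\tau,\tau'$, satisfy
\begin{equation}\label{eq:compat}
\tau(u,v)+\tau'(u',v')\le w(u,v')+w(u',v)
\end{equation}
for all $u,v\in U$ and $u',v'\in U'$ such that $(u,v')$ and $(u',v)$ are matrix edges.
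\end{definition}

Batches are only used for accounting. Their operations need not be executed together.

\begin{theorem}\label{thm:step}
Let $G$ be in normal form with $n$ vertices, and let $p_0\le p\le n$ for a large constant $p_0$. There is a randomized algorithm that, given a potential under which $k$ special edges and no other edges are negative, does one of the following: it finds such a potential with at most $k/2$ negative edges, it correctly reports a negative cycle, or it gives up. It gives up with probability at most $1/p$. Its operations can be partitioned into $p^{0.001}$ batches, except possibly for the last operation if it finds no potential. It takes $\tilde O(p^{0.001}n)$ additional time.
\end{theorem}

\begin{theorem}\label{thm:ds}
Let $p=\log^{100}n$. After preprocessing $G$ in $O(n^2)$ expected time, any pass or listing can be executed in $O(n^2)$ time. The passes and listings of a batch that is chosen independently of the preprocessing take $O(n^2/\log^{1.4}n)$ expected time in total.
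\end{theorem}

We prove Theorem~\ref{thm:ds} in Section~\ref{sec:ds}. We first explain how the two theorems give our results, starting with a way to execute the solves.

\begin{corollary}\label{cor:sparse}
A feasible potential can be found, or a negative cycle reported, in expected time $O(n^{1.9}(m+n)^{0.05}\log^2n)$.
\end{corollary}
\begin{proof}
We prove the bound with a large constant $C$ by induction on $m+n$. If $n$ is bounded or $m\le n^{1.05}$, use Theorem~\ref{thm:fineman}. Otherwise let $\gamma=m/n^2$ and $p=\gamma^{-1.04}\log^{30}n\le n$. Put the graph in normal form and apply Theorem~\ref{thm:step} until no negative edge is left. The expected number of batches is $O(p^{0.001}\log n)$.

With Fibonacci heaps~\cite{FT}, a batch costs $O(m)$ apart from its solves, for a total of $O(\gamma^{0.05}n^2\log^2n)$. For each solve, we recurse on the real parts of the weights and then run Dijkstra's algorithm. The solves of a batch have $O(n)$ vertices and $O(n^2/p)$ edges in total, so they cost $O(Cp^{-0.05}n^2\log^2n)$. Over all batches this is at most $\frac C2\gamma^{0.05}n^2\log^2n$, because $p^{-0.049}\log n\le\gamma^{0.05}\log^{-0.4}n$.
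\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sources}]
Build the structure of Theorem~\ref{thm:ds} and iterate Theorem~\ref{thm:step} with $p=\log^{100}n$. The result of a pass or listing is unique, so the sequence of operations is independent of the preprocessing. There are $O(\log^{1.1}n)$ batches in expectation. Each costs $O(n^2/\log^{1.4}n)$ for passes and listings, and $O(n^2/\log^3n)$ for solves by Corollary~\ref{cor:sparse}. The expected number of operations outside batches is $O(1)$. The total is $O(n^2)$. Once a feasible potential is known, the distances from a source take one pass, which is a batch by itself.
\end{proof}

The rest of this section proves Theorem~\ref{thm:step}. We assume that $G$ has no negative cycle until the end of Section~\ref{sec:recurrence}.

\subsection{The Recursive Problem}

Let $\epsilon=10^{-4}$, and let $M$ be the least integer with $(1+\epsilon)^M\ge20/\epsilon$. Let $K=\lceil p^{c_0}\rceil$, where the small constant $c_0>0$ is fixed in Section~\ref{sec:recurrence}. No exponent written $K^{O(1)}$ depends on $c_0$. For $0\le i\le M$, set
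\[ \alpha_i=K^{-(1+\epsilon)^i},\qquad \kappa_i=\alpha_i^{-1/2}, \]
so that $\kappa_M^\epsilon\ge K^{10}$. Since $p$ is large, $K^\epsilon$ exceeds any fixed power of $\log p$, and $e^{-\Omega(K)}$ is below any fixed power of $1/p$.

A \emph{task} $(V,H,N,y,\delta)$ consists of a vertex set $V$, a set $N$ of \emph{pending} special edges inside $V$, a set $H$ of other edges inside $V$ that includes all matrix edges there, a potential $y$ feasible for $H$, and a number $\delta>0$. A pending edge is \emph{deep} if some walk in $H+N$ that ends with it has $w_y\le-\delta$. An \emph{answer} consists of disjoint sets $S,F\subseteq N$ and a potential $\phi$ such that the edges of $F$ are deep, $\phi$ is feasible for $H+S$, and $y-\delta\le\phi\le y$. The answer \emph{covers} $S\cup F$. To \emph{complete} a task is to find an answer that covers all but a $K^{-6}$ fraction of $N$.

For Theorem~\ref{thm:step} it suffices to complete the \emph{root task}. Its graph is $G$, its pending edges are the negative ones, and $\delta$ exceeds their total absolute weight, so that no edge is deep.

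\paragraph{Clipping.} Any potential $\phi$ feasible for $H+S$ can be turned into an answer. Replace it by $\max\{y-\delta,\cl_{H+S}(y)\}$, and move to $F$ the edges of $S$ whose head now has label $y-\delta$. These edges are deep by (G1), and the others are non-negative. This takes one pass. If $\phi-y$ takes values in an interval of length $c$, the output of the pass lies between $y-c$ and $y$. A task with $|V|\le n/p$ is completed in the same way, using a solve for $\cl_{H+N}(y)$.

\paragraph{Subtasks.} A subtask has the form $(V_i,H[V_i],N_i,y_i,\delta_i)$ with $V_i\subseteq V$ and $N_i\subseteq N$. The \emph{limit} of a task is the function $y(v)-y(u)+10\delta$. We will ensure that it bounds every threshold used for the task, including in its subtasks. A family of subtasks is \emph{separated} if their vertex sets are disjoint and every two of their limits satisfy~\eqref{eq:compat}.

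\begin{lemma}\label{lem:progress}
Given a task with $|V|>n/p$, with probability at least $1-p^{-10}$ we can find an answer that covers at least $\kappa^{-3\epsilon}|N|$ edges, for some $\kappa\in\{\kappa_0,\dots,\kappa_M\}$. This takes $K^{O(1)}\tilde O(|V|)$ time and the following.
\begin{enumerate}
\item $K^{O(1)}$ batches, each with total size at most $|V|^2/p$ and at most one pass or listing. All thresholds are at most $y(v)-y(u)+6\delta$.
\item The completion of at most $\kappa^\epsilon$ separated families of subtasks. Each subtask has $|V_i|\le|V|/\kappa$ and $\delta_i\le\delta/2$, and $y_i-y$ takes values in an interval of length $4\delta$.
\end{enumerate}
\end{lemma}

We prove the lemma in the next three subsections. To simplify notation, assume that $y=0$. Hops are pending edges, and a \emph{link} from $e$ to $e'$ is a path in $H$ from $e^+$ to $e'^-$.

\subsection{Bounded Searches}

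Let $g=\lceil100/\alpha_M\rceil$, $h_M=5K^2$, $h_{i-1}=4h_i+5g$, and $h^*=2h_0$. If half of the pending edges are non-negative, return them as $S$; otherwise discard the non-negative ones. Next run $h^*$ rounds from the zero labels, never lowering a head below $-\delta$. An edge whose head reaches $-\delta$ is deep. If half of the edges do so, return them as $F$; otherwise discard them. Let $N$ now denote the remaining edges and $k=|N|$, which is at least a quarter of the original number. Then
\begin{equation}\label{eq:shallow}
\text{every walk in $H+N$ with at most $h^*$ hops has weight greater than $-\delta$.}
\end{equation}
Indeed, the shortest prefix of weight at most $-\delta$ would end with a discarded edge. If $k\le h^*$, then $k$ rounds give an answer with $S=N$. So assume that $k>h^*$.

For a \emph{pivot} $s\in N$, start from the label $0$ at $s^+$ and $3\delta$ elsewhere. Let $b^i$ be the labels after $i$ rounds, and let $a^i$ be the same in the reversed graph. We only use $i<h^*$. All labels lie in $(-\delta,3\delta]$, and $b^i$ and $-a^i$ are feasible for $H$. A label is \emph{genuine} if it is attained by a walk from $s^+$ (for $b^i$) or to $s^+$ (for $a^i$).

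\begin{fact}\label{fact:labels}
Let $\omega$ be a $(u,v)$-walk in $H+N$, and let $X=b^i(u)+w(\omega)+a^{i'}(v)$.
\begin{enumerate}
\item If $\omega$ is empty or a single hop and $X\le\delta$, then both labels are genuine. In particular, $b^i+a^{i'}\ge0$, and $X>0$ if $\omega$ is a hop.
\item If $X<0$ and $\omega$ ends with a pending edge, then that edge is deep.
\end{enumerate}
\end{fact}
\begin{proof}
If both labels are genuine, $X$ is the weight of a closed walk. By~\eqref{eq:shallow}, any other label exceeds $2\delta$, even after extending its walk by one hop. Both statements follow since every label exceeds $-\delta$.
\end{proof}

For $r<\delta$, the \emph{ball} $B_h(s,r)$ is the set of pending edges that lie with $s$ on a closed walk of weight at most $r$ with at most $h$ hops. Note that $e\in B_h(s,r)$ if and only if $s\in B_h(e,r)$. By Fact~\ref{fact:labels}, $O(h)$ passes determine these balls around $s$ for all $r$. Let $r_i(s)$ be the least $r<\delta$ with $|B_{h_i}(s,r)|\ge\alpha_ik$, or $\delta$ if there is none. For $1\le i\le M$, call $s$ \emph{$i$-isolated} if $r_{i-1}(s)>100r_i(s)$.

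We combine solutions of subtasks by the following step.

\begin{lemma}[Pushing]\label{lem:push}
Let $x$ and $z$ be feasible for $H$, with $x-\lambda\le z\le x$, and let $S\subseteq N$. Suppose that $U$ contains the endpoints of $S$ and all links between edges of $S$ with $w_x<\lambda$. Given a feasible potential for $H[U]+S$, two passes compute a potential $z'$ feasible for $H$ such that
\begin{enumerate}
\item $\max\{x-\lambda,\cl_{H+S}(z)\}\le z'\le z$,
\item every $e\in S$ has $w_{z'}(e)\ge0$ or $z'(e^+)=x(e^+)-\lambda$, and
\item every vertex with $z'<z$ is reached from a head of $S$ by a path in $H$ with $w_x<\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compute $\psi=\cl_{H[U]+S}(z)$, lower $z$ at each head of $S$ to $\max\{\psi,x-\lambda\}$, and take the closure in $H$. Properties (1) and (3) are immediate. By (3), any path that lowers a tail of $S$ lies in $U$, so $z'\ge\psi$ on these tails. The last closure does not change heads, by (G1). So if $z'(e^+)>x(e^+)-\lambda$, then $z'(e^+)=\psi(e^+)\le z'(e^-)+w(e)$.
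\end{proof}

\subsection{Isolated Balls}

Suppose that at least $k/(2M)$ edges are $i$-isolated. Draw $T=\lfloor1/(2\alpha_{i-1})\rfloor$ random pending edges. Call a draw $s$ a \emph{center} if it is $i$-isolated and no other draw lies in $B_{h_{i-1}}(s,100r_i(s))$. This ball has fewer than $\alpha_{i-1}k$ edges, so the expected number of centers is at least $T/(4M)$. With probability $1-e^{-\Omega(K)}$, one of $K$ trials gives at least $T/(8M)$ centers. The algorithm makes these trials for every $i$, and moves to Section~\ref{sec:growing} if all fail.

Let $h=h_i$. For a center $s$, write $R=r_i(s)<\delta/100$, $B=B_h(s,R)$, $a=a^h$ and $b=b^h$. Every endpoint of $B$ lies with $s^+$ on a closed walk of weight at most $R$ with at most $h$ hops, and these hops all belong to $B$. Define the subtask
\[ (V_s,H[V_s],B,b,2R),\qquad V_s=\{v:a(v)+b(v)\le10R\}. \]
All labels on $V_s$ are genuine. A walk in $V_s$ ending at a head $v$ of $B$ has $w_b\ge-a(v)-b(v)\ge-R$, so the subtask has no deep edge.

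These subtasks are separated. For centers $s\ne s'$, every closed walk through both with at most $h_{i-1}$ hops has weight greater than $100\max\{R,R'\}$. Hence $V_s$ and $V_{s'}$ are disjoint. Applying this to the walk $s^+\leadsto u\to v'\leadsto s'^+\leadsto u'\to v\leadsto s^+$ gives
\[ w(u,v')+w(u',v)>b(v)-b(u)+b'(v')-b'(u')+80\max\{R,R'\}, \]
as required. Keep the half of the centers with the smallest sets $V_s$, so that $|V_s|\le|V|/\kappa_{i-1}$, and complete their subtasks. Each returns a set $S_s\subseteq B$ of at least $\alpha_ik/2$ edges and a feasible potential for $H[V_s]+S_s$. We merge these solutions one at a time.

\begin{claim}\label{clm:merge}
Let $S$ be contained in the balls of centers other than $s$, and let $z$ be feasible for $H+S$, with values in $[-\delta,0]$. Using $K^{O(1)}$ passes with outputs in $[-4\delta,\delta]$, we can find a potential in this range that is feasible for $H$, for half of $S_s$, and for all but $2k/g$ edges of $S$.
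\end{claim}
\begin{proof}
Let $z^*=\cl_{H+S+B}(z)$. Consider a walk in $H+S+B$, and its part from the tail $u$ of its first edge in $B$ to the head $v$ of its last one. Replace this part by $u\leadsto s^+\leadsto v$, using the closed walks of $u$ and $v$. The unused halves of these two closed walks form a closed walk with the removed part, so the weight increases by at most $2R$. The new part has at most $2h$ hops, so its $w_z$-weight exceeds $-2\delta$ by~\eqref{eq:shallow}. It follows that $z^*\ge-4\delta$, and that $2h$ rounds over $H+S$ with hops $B$ lower $z$ to a potential with
\[ z^*\le z\le z^*+2R. \]
We maintain this from now on. Every walk in $H+S+B$ then has $w_z\ge-2R$. So both halves of the closed walk of an endpoint of $B$ have $w_z\le3R$.

Let $\lambda=R/(5g)$. A link between edges of $B$ with $w_z<\lambda$ has $a+b\le7R$ on all its vertices, so it lies in $V_s$. We may therefore push $S_s$ by Lemma~\ref{lem:push} with $x=z$, obtaining $z'$. If more than half of the heads of $S_s$ drop by $\lambda$, replace $z$ by $\cl_{H+S}(z')$ and repeat. This happens at most $4R/\lambda=20g$ times. In the end, $z'$ is feasible for half of $S_s$.

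It remains to restore most of $S$. Give length $w_z$ to the edges of $H$ and $w_z+\lambda$ to those of $S$. For $e\in S$, let $f(e)$ be the distance from the heads of $S_s$ to $e^-$. Among the intervals $[2j\lambda,2(j+1)\lambda)$ with $1\le j\le g$, choose one containing at most $k/g$ values $f(e)$, and delete these edges from $S$. Do the same for the distances from $e^+$ to the tails of $S_s$. We only need distances below $R$, so both passes can have outputs within $R$ of $z$, lying in $[z,z+R]$.

We claim that taking the closure of $z'$ in $H+S$ now lowers no tail of $S_s$, which finishes the proof. Otherwise, some path from a head to a tail of $S_s$ has $w_z<\lambda$ and uses a remaining edge $e\in S$. Along its edges in $S$, the value $f$ starts below $\lambda$ and grows by less than $2\lambda$ at a time, so it cannot pass the deleted interval. Thus $f(e)<2g\lambda$, and likewise in the other direction. So $e$ lies on a walk from a head to a tail of $S_s$ with at most $4g+1$ hops and $w_z\le R$. Close this walk through $s$, and attach the closed walk from $e$ to its own center $s'$. The result has at most $3h+4g+1\le h_{i-1}$ hops and weight at most $7R+R'$, contradicting the choice of centers.
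\end{proof}

Start from $S=\emptyset$, apply Claim~\ref{clm:merge} to each center, and clip after each application. Each center increases $|S|+|F|$ by at least $\alpha_ik/4-2k/g\ge\alpha_ik/5$. We cover $\Omega(T\alpha_ik)=\Omega(\kappa_{i-1}^{-2\epsilon}k)$ edges, which proves Lemma~\ref{lem:progress} in this case with $\kappa=\kappa_{i-1}$.

\subsection{Growing Balls}\label{sec:growing}

We may now assume that at least $k/2$ edges are not isolated for any $i$. These edges satisfy $r_0\le100^Mr_M$. We prove Lemma~\ref{lem:progress} with $\kappa=\kappa_M$, so we can afford to lose small powers of $K$.

Choose a random pivot $s$, and define
\[ \rho_j(e)=b^j(e^-)+w(e)+a^j(e^+)\in(0,6\delta],\qquad \pi_j(v)=a^j(v)+b^j(v). \]
Let $B(e)=B_{h_M}(e,\rho_{h_0}(e)/K)$. Draw $\lfloor1/(2\alpha_M)\rfloor$ further random edges and compute their balls. Let $I$ be the set of edges $e$ for which $B(e)$ contains none of them.

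With probability at least $\alpha_0=1/K$ we have $\rho_{h_0}(e)\le6r_0(e)$. For a non-isolated edge, this implies $|B(e)|<\alpha_Mk$, and then $e\in I$ with probability at least $1/2$. So $\mathbb E|I|\ge k/(4K)$. On the other hand, an edge with $|B(e)|>K\alpha_Mk$ joins $I$ with probability $e^{-\Omega(K)}$. Keep the largest $I$ from $K^2$ trials. With probability $1-e^{-\Omega(K)}$,
\begin{equation}\label{eq:light}
|I|\ge k/(8K),\quad\text{and all but $\alpha_Mk$ edges of $I$ have }|B(e)|\le K\alpha_Mk.
\end{equation}
Remove $s$ from $I$. Since pending edges are negative, (G1) gives $b^{j+1}(e^+)=b^j(e^-)+w(e)$ and $a^{j+1}(e^-)=w(e)+a^j(e^+)$ for $e\in I$. Hence
\begin{equation}\label{eq:widths}
\rho_j(e)\le\pi_j(e^\pm)\le\rho_{j-1}(e).
\end{equation}

\paragraph{Scales.} Collect the positive values $\rho_j(e)$ and $\pi_j(v)$ for $h_0\le j\le h_0+\lceil3\log p\rceil+1$. Greedily cover them by intervals $[\theta_i,K\theta_i)$ with $\theta_{i+1}\ge K\theta_i$, called \emph{scales}, and add three empty scales at each end. Let $c(i)$ be the number of values in scale $i$. Let $\nu$ be the probability distribution on scales proportional to $\max_{i'}\lceil2^{-|i-i'|}c(i')\rceil$. Then $\nu(i\pm1)\le2\nu(i)$, and scales of total mass $\zeta$ contain $O(\zeta|V|\log p)$ values.

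Let $\sigma_j(e)$ be the scale of $\rho_j(e)$, and let $\zeta_j(e)$ be the mass of $[\sigma_j(e),\sigma_{j-1}(e)]$. This mass can halve at most $3\log p$ times in a row before falling below $p^{-3}$. So there are $j>h_0$ and $\Omega(|I|/\log^2p)$ edges of $I$ that all satisfy the same one of the following:
\begin{enumerate}
\item[(A)] $\zeta_j(e)<p^{-3}$;
\item[(B)] $\zeta\le\zeta_j(e)<2\zeta$ and $\zeta_{j+1}(e)\ge\zeta/2$, for a common value $\zeta$.
\end{enumerate}
Keep only these edges, and write $a=a^j$, $b=b^j$ and $\pi=\pi_j$.

\paragraph{Classes.} In both cases we group a constant fraction of the edges into \emph{classes}. A class has parameters $R\le\bar R$ with $R\le\rho_j(e)\le\rho_{j-1}(e)\le\bar R$ for all its edges. The classes are ordered so that $K\bar R\le R'$ whenever $R'$ belongs to a higher class. Each class receives its own labels $x$. For a given class, call a vertex
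\begin{align*}
\text{a \emph{good source} if }&\ x+a\ge R/8\ \text{ and }\ b-x\le2\bar R,\\
\text{a \emph{good target} if }&\ b-x\ge R/8\ \text{ and }\ x+a\le2\bar R.
\end{align*}
We use three observations.

\emph{Shifting.} Suppose that every edge of a class has $(x+a)(e^+)\ge0$, $(b-x)(e^-)\ge0$ and $w_x(e)\le0$. The first two quantities sum to $\rho_j(e)-w_x(e)\ge R$. So after discarding at most half of the class and adding $R/4$ or $-R/4$ to $x$, both are at least $R/4$. By~\eqref{eq:widths}, we then also have $(b-x)(e^+)\le\bar R$ and $(x+a)(e^-)\le\bar R$. Thus heads are good sources and tails are good targets, with $R/8$ to spare.

\emph{Separation.} If $u$ is a good source of one class, $v$ is a good target of another, and $R'$ belongs to the higher of the two, then
\begin{equation}\label{eq:margin}
x(u)+d_H(u,v)-x(v)\ge R'/8-2R'/K\ge R'/10.
\end{equation}
This follows from $d_H(u,v)\ge a(u)-a(v)$ if the class of $u$ is higher, and from $d_H(u,v)\ge b(v)-b(u)$ otherwise.

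\emph{Gluing.} Let $S$ be a set of edges whose heads are good sources and whose tails are good targets. Suppose that $w_x\ge0$ on $S$ and on all links between edges of $S$ in the same class. Take the closure in $H$ of the labels that equal $x$ on the heads of $S$ and $3\delta$ elsewhere. By~\eqref{eq:margin}, each tail of $S$ receives a label of at least $x$. So the result is feasible for $H+S$. Its values lie in $[-3\delta,3\delta]$, and clipping gives an answer that covers $S$.

\paragraph{Case (A).} Mark the two extreme scales, and every scale at which the cumulative mass passes a point of a randomly shifted grid of spacing $p^{-2}$. Keep $e$ if there is no mark in $[\sigma_j(e)-2,\sigma_{j-1}(e)+2]$. This fails with probability $O(1/p)$, so the best of $K$ trials keeps half of the edges with probability $1-e^{-\Omega(K)}$. The kept edges between consecutive marks $i<i'$ form a class $P$, with $R=\theta_{i+2}$ and $\bar R=\theta_{i'-2}$.

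Let $U$ be the set of vertices for which the scale of $\pi$ is strictly between $i$ and $i'$. It contains the endpoints of $P$ by~\eqref{eq:widths}. These sets are disjoint and have size at most $|V|/p$, so one batch of solves computes $\psi=\cl_{H[U]+P}(b)$ for all classes. If $\psi(e^+)<-a(e^+)$, then $e$ is deep by Fact~\ref{fact:labels}. For the other edges, set $x(e^-)=\psi(e^-)$ and $x(e^+)=\psi(e^-)+w(e)\ge\psi(e^+)$, and shift.

Consider a link from $e$ to $e'$ in the class. If it stays in $U$, it has $w_x\ge0$. Otherwise it visits a vertex $v$ with $\pi(v)\le R/2$ or $\pi(v)\ge2\bar R$. By feasibility of $-a$ and $b$, its $w_x$-weight is at least both of
\[ (x+a)(e^+)+(b-x)(e'^-)-\pi(v)\qquad\text{and}\qquad\pi(v)-(b-x)(e^+)-(x+a)(e'^-), \]
and one of these is non-negative. So we can glue. Together with the deep edges, this covers at least $k/K^2$ edges, without any subtask.

\paragraph{Case (B).} Mark each scale $i$ independently with probability $\min\{1/2,\nu(i)/\zeta\}$. Keep $e$ if there is a mark in $[\sigma_{j+1}(e),\sigma_j(e)]$ and none in $(\sigma_j(e),\sigma_{j-1}(e)+2]$. The first interval has mass at least $\zeta/2$ and the second at most $14\zeta$. So $e$ is kept with constant probability, and we again take the best of $K$ trials. Assign $e$ to the highest mark $i\le\sigma_j(e)$. The edges assigned to $i$ form a class with $R=\theta_i$ and $\bar R=\max\rho_{j-1}(e)$. They also satisfy
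\begin{equation}\label{eq:upper}
\rho_{j+1}(e)<KR.
\end{equation}
For each class, let $\lambda=R/K^4$.

For $l\ge j+2$, the numbers $-w_{b^l}(e)=b^l(e^+)-b^{l+1}(e^+)$ are non-negative, and they sum to at most $(b^{j+2}+a^{j+1})(e^+)=\rho_{j+1}(e)$. By~\eqref{eq:upper}, at most $2K^5$ of them exceed $\lambda/2$. Hence for one of the first $K^6$ values of $l$, the potential $x=b^l$ satisfies
\begin{equation}\label{eq:tight}
-\lambda/2\le w_x(e)\le0
\end{equation}
for half of the edges. Keep these. Since $-a\le x\le b$, we can shift each class, which does not affect $w_x$.

For a class $P$, let $V_P$ consist of its endpoints and all vertices that are both good sources and good targets for it. These sets are disjoint, since $R/4\le\pi\le4\bar R$ on $V_P$. For $Q\subseteq P$, let $J(Q)$ consist of the endpoints of $Q$ and all vertices that are within $w_x$-distance $\lambda$ in $H$ both from a head of $Q$ and to a tail of $Q$. Feasibility of $-a$ and $b$, and the room left after shifting, give $J(Q)\subseteq V_P$.

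Let $L=10K\alpha_Mk$. A class is \emph{large} if it has more than $L$ edges. There are $K^{O(1)}$ large classes, and we decompose each of them.

\begin{lemma}\label{lem:cells}
Using $K^{O(1)}$ passes, with probability at least $1-p^{-15}$ we can find a sequence of $K^{O(1)}$ disjoint \emph{cells} in a large class $P$, with at least $|P|/6$ edges in total, such that
\begin{enumerate}
\item every link from a later cell to an earlier one has $w_x>30\lambda$, and
\item each cell $Q$ has at most $L$ edges or is \emph{sparse}, meaning that at most $|V|^2/p$ matrix edges inside $J(Q)$ have $w_x\le\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the single piece $P$, and process any piece $Q$ with more than $L$ edges as follows. Let $\Delta=30\lambda$. Give length $w_x$ to the edges of $H$ and length $\Delta$ to those of $Q$. Let $\Out(X,r)$ be the set of edges of $Q$ whose tail is within distance $r$ from $X$. Define $\In(X,r)$ symmetrically. We only need distances below $3K^2\Delta$, so all passes stay within $\delta$ of $b^l$.

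An edge in both $\Out(e^+,2K^2\Delta)$ and $\In(e^-,2K^2\Delta)$ lies with $e$ on a closed walk with at most $h_M$ hops. By~\eqref{eq:tight}, its weight is at most $4K^2\Delta\le\rho_{h_0}(e)/K$. So the intersection of the two sets lies in $B(e)$. By~\eqref{eq:light}, for all but $|Q|/K$ edges $e\in Q$, one of the two sets has at most $0.55|Q|$ edges.

Draw $K$ random test edges from $Q$, and compute distances to and from each. Call a set \emph{light} if it contains at most $2/3$ of them. By the Chernoff and Markov inequalities, with probability $1-e^{-\Omega(K)}$, at least $2/3$ of the edges of $Q$ have a light out-set or in-set. By symmetry, suppose that the set $Q'$ of edges with light out-sets has size at least $|Q|/3$.

Let $Y$ be the set of vertices within distance $\lambda$ from the heads of $Q'$. Draw $p^{20}$ random vertices of $V$, or take all of $V$ if it is smaller. Let $X$ be the set of drawn vertices in $Y$. For each $v\in X$, the set $\Out(v,K^2\Delta)$ is light. The draws are independent of the test edges. So by a union bound, with probability $1-e^{-\Omega(K)}$ all these sets have at most $\frac34|Q|$ edges.

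Suppose first that $|\Out(X,\Delta)|<|Q|/8$. Make $Q''=Q'\setminus\Out(X,\Delta)$ a cell and discard the rest of $Q$. It has at least $|Q|/5$ edges. A matrix edge $(u,v)$ inside $J(Q'')$ has $u\in Y$, and $v$ is entered by no edge from $X$ with $w_x\le\lambda$. A vertex with $d$ such edges from $Y$ has none from $X$ with probability at most $(1-d/|V|)^{p^{20}}$. So the expected number of matrix edges inside $J(Q'')$ with $w_x\le\lambda$ is at most $|V|^2/p^{20}$. The probability that we create a cell here that is not sparse is thus at most $p^{-19}$.

Otherwise, start with $r=\Delta$, and write $A=\Out(X,r)$ and $Z=\Out(X,r+2\Delta)\setminus A$. Repeat the first applicable rule until neither applies.
\begin{itemize}
\item If $|A|>|Q|/4$ and $|X|>1$, split $X$ into halves and keep the half with the larger $A$.
\item If $|Z|>|Q|/K$, increase $r$ by $2\Delta$.
\end{itemize}
We always have $|A|\ge|Q|/8$. There are $O(\log p)$ halvings, with at most $K$ consecutive increases, so $r\le K^2\Delta$. At the end, $|A|\le|Q|/4$ or $|X|=1$, and in both cases $|A|\le\frac34|Q|$. Discard $Z$, and replace $Q$ by $Q\setminus(A\cup Z)$ followed by $A$. Every link from $A$ to the other piece has $w_x>\Delta$.

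Both pieces have at most $\frac78|Q|$ edges. So there are $O(\log K)$ levels, each processing at most $1/\alpha_M$ pieces, and the sets $Z$ remove an $O(\log K/K)$ fraction of $P$.
\end{proof}

Give each cell $Q$ of a large class the vertex set $U=J(Q)$. Any other class $P$ is a single cell with $U=V_P$. The tasks $(U,H[U],Q,x,\lambda)$ are separated. For different classes, this follows by adding~\eqref{eq:margin} for the two edges in~\eqref{eq:compat}. Within a class, the sets $U$ are disjoint, and a matrix edge from a later set to an earlier one has $w_x>28\lambda$, while an edge in the other direction has $w_x\ge0$.

Discard the cells with at most $L$ edges and more than $|V|/\kappa_M$ vertices. This loses at most $\kappa_ML\le k/K^3$ edges. Let $N_0$ be the set of edges in the remaining cells, so that $|N_0|\ge k/K^{1.5}$. We now perform stages $\ell=0,\dots,5K^5-1$, all with the same $x$ and the same cells.

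In stage $\ell$, complete the task of each cell $Q$ with pending set $Q\cap N_\ell$. For cells with at most $L$ edges, this is one separated family of subtasks. For a sparse cell, list the matrix edges with $w_x\le\lambda$, run a solve without the other matrix edges, and clip. The omitted edges remain non-negative because labels move by at most $\lambda$. Then, in each large class, start from $z=x$ and push the sets $S$ returned by its cells in order, using Lemma~\ref{lem:push}. A push never lowers a tail of an earlier cell, and all passes stay within $2\lambda$ of $x$.

Let $N_{\ell+1}$ consist of the edges returned as deep and those whose head was pushed to $x-\lambda$. Let $S_\ell$ be the set of the other covered edges. Each class has labels between $x-\lambda$ and $x$ under which its edges in $S_\ell$, and all links between them, are non-negative. For a single-cell class, this uses that every link with $w_x<\lambda$ lies in $V_P$. So each $S_\ell$ can be glued into an answer.

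Every $e\in N_{\ell+1}$ ends a walk with $w_x\le-\lambda$ that starts with an edge of $N_\ell$ in its class. Concatenate such walks. Consecutive ones share an edge, which costs at most $\lambda/2$ by~\eqref{eq:tight}. So every $e\in N_\ell$ ends a walk $\omega$ that starts with an edge $e'$ of its class and has $w_x(\omega)\le-\ell\lambda/2$. Since $-a^{j+2}\le b^l\le b^{j+2}$,
\[ b^{j+1}(e'^-)+w(\omega)+a^{j+1}(e^+)\le\rho_{j+1}(e')+w_x(\omega)+\rho_{j+1}(e). \]
For $\ell=5K^5$ this is negative by~\eqref{eq:upper}. By Fact~\ref{fact:labels}, all edges of $N_{5K^5}$ are deep for the original task.

The stages leave at most $5|N_0|/K$ edges uncovered. So $N_{5K^5}$ or one of the sets $S_\ell$ has at least $k/K^7$ edges, and we return the corresponding answer. We used $5K^5\le\kappa_M^\epsilon$ families. This finishes the proof of Lemma~\ref{lem:progress}.

\subsection{Solving the Recurrence}\label{sec:recurrence}

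To complete a task with $|V|>n/p$, maintain an answer $(S,F,\phi)$ with $\phi\ge\cl_{H+N}(y)$, initially $(\emptyset,\emptyset,y)$. Apply Lemma~\ref{lem:progress} to $(V,H+S,N\setminus(S\cup F),\phi,\delta)$, add the returned sets to $S$ and $F$, clip with respect to $y$, and repeat. Since $\cl_{H+N}(y)\le\phi\le y$, an edge that is deep for $\phi$ is deep for $y$.

All thresholds obey the limit of the task. Its own exceed $y(v)-y(u)$ by at most $7\delta$. By induction, those of a subtask exceed it by at most $\delta+4\delta+10\cdot\delta/2=10\delta$. So we can merge the $j$th batches of all members of a separated family, for each $j$, and~\eqref{eq:compat} still holds. By induction, a batch of a task on $V$ has total size at most $|V|n/p$ and at most $|V|p/n$ passes and listings. The merged sets are therefore batches.

Let $Z(\bar n)$ bound the number of batches for a task with at most $\bar n$ vertices. Then $Z(\bar n)=1$ for $\bar n\le n/p$. Each value of $\kappa$ occurs at most $7\kappa^{3\epsilon}\ln K$ times before a task is complete, so for a constant $c$,
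\[ Z(\bar n)\le K^c+\sum_{i=0}^M7\kappa_i^{4\epsilon}\ln K\cdot Z(\bar n/\kappa_i). \]
Since $\sum_i7\kappa_i^{-\epsilon}\ln K\le1/2$, induction gives $Z(\bar n)\le2K^c(\kappa_M\bar np/n)^{5\epsilon}$ for $\bar n>n/(\kappa_Mp)$. Thus $Z(n)\le K^{O(1)}p^{5\epsilon}\le p^{0.001}$ if $c_0$ is small enough. The same count bounds the additional time by $\tilde O(p^{0.001}n)$ and the number of uses of Lemma~\ref{lem:progress} by $p^2$. We give up if a set produced by a random step, or the output of a listing, violates its size bound. This has probability at most $1/p$.

\paragraph{Negative cycles.} For a general graph, the algorithm checks the consequences of our assumption that there is no negative cycle:
\begin{itemize}
\item no solve finds a negative cycle;
\item the computed labels satisfy the inequalities in Fact~\ref{fact:labels}(1);
\item each execution of Claim~\ref{clm:merge} obeys its bounds on labels and repetitions, and its result is feasible as stated;
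\item the subtasks of isolated balls and the root task return $F=\emptyset$.
\end{itemize}
If a check fails, there is a negative cycle, and we report it at once. The assumption was otherwise used only to show that the edges placed in $F$ are deep, and this matters only for the soundness of the last check. So as long as the checks succeed, all potentials are feasible as claimed and the accounting above applies. This concludes the proof of Theorem~\ref{thm:step}.

\section{Dijkstra's Algorithm in Subquadratic Time}\label{sec:ds}

In this section, we prove Theorem~\ref{thm:ds}. Set
\[ t=\lceil\log^{0.9}n\rceil,\qquad\eta=\log^{-0.8}n,\qquad\mu=\log^{-0.1}n. \]
We first describe a way to group the entries of a matrix, and then apply it twice.

\subsection{Types and Buckets}

Let $W$ be a matrix, possibly with missing entries, whose rows $\cL$ we call \emph{lines} and whose columns $\cP$ we call \emph{positions}. Let $\deg\ell$ be the number of entries of line $\ell$. As in (G3), assume that for $v\ne j$ the differences $W(\ell,v)-W(\ell,j)$ are distinct. Let $q$ be an integer with $\log q=\Theta((\log\log n)^2)$. Some entries will be set aside as \emph{loose}.

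\paragraph{Types.} Draw a pool of $q$ independent random positions. The \emph{samples} of a line are the first $t$ draws at which it has an entry. Entries at pool positions, and entries of lines with fewer than $t$ samples, are loose. A line with $\deg\ell\ge|\cP|/\sqrt q$ has too few samples with probability $e^{-\Omega(\sqrt q)}$.

For each pair $j,j'$ of pool positions, sort the differences $W(\ell,j)-W(\ell,j')$. Choose at most $q^7$ breakpoints so that each open interval they define contains at most $|\cL|/q^7$ differences. The \emph{type} of a line records its samples and, for each pair of them, the breakpoint or open interval that contains its difference. For fixed samples, a type is a face of an arrangement of at most $t^2q^7$ hyperplanes in dimension $t$. So there are $q^{O(t)}=n^{o(1)}$ types.

\paragraph{Slots.} Independently draw $q^2$ random \emph{reference lines}. The \emph{cuts} for positions $(v,j)$ are the values $W(\ell,v)-W(\ell,j)$ of the reference lines that have both entries. For a type $A$ and a position $v$ outside the pool, consider the functions
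\[ f_{j,c}(\ell)=W(\ell,j)+c\qquad(\ell\in A), \]
where $j$ is a sample of $A$ and $c$ is a cut for $(v,j)$. Two functions $f_{j,c}$ and $f_{j',c'}$ compare in the same way on all lines of $A$, unless $c'-c$ lies in the open interval that $A$ records for $j,j'$. If this exception occurs, declare all entries of $A$ at $v$ loose. For fixed $v$ there are at most $q^6$ choices of $j,j',c,c'$, so at most $|\cL|/q$ lines are affected. Altogether, the expected number of loose entries is
\begin{equation}\label{eq:error}
O\big(|\cL||\cP|/\sqrt q+q(|\cL|+|\cP|)\big).
\end{equation}
For every other pair $(A,v)$, the functions form a chain. After identifying equal functions and adding $\pm\infty$, consecutive functions $f<f'$ define at most $q^3$ \emph{slots}. An entry is in the slot with $f(\ell)\le W(\ell,v)<f'(\ell)$.

\paragraph{Buckets.} We group the entries of $(A,v)$ into \emph{buckets}, in one of two modes. In \emph{fine mode}, each nonempty slot is a \emph{small} bucket. Binary search takes $O(\log q)$ time per entry.

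In \emph{coarse mode}, we do the same if there are fewer than $\mu|A|$ entries. Otherwise, find the first slot that, together with the lower ones, holds at least $\mu|A|$ entries. Randomized selection does this with an expected $O(1)$ comparisons per entry: locate the slot of a random entry, compare all entries with its two ends, and recurse on one side. The slot found is a \emph{big} bucket. All higher slots together form a second big bucket, the \emph{top} bucket. The lower slots, which hold fewer than $\mu|A|$ entries, are small buckets. Since $\mu\log q=o(1)$, coarse mode takes $O(|\cL||\cP|)$ expected time.

In both modes, all other work takes $(|\cL|+|\cP|)n^{o(1)}$ time. The \emph{floor} of a bucket is the function at its lower end.

\paragraph{Probes.} A \emph{probe} $(\ell,v,\tau)$ \emph{opens} the buckets at $v$ of the type of $\ell$ whose floor satisfies $f(\ell)\le\tau$. Let $\chi$ be a function on pairs of positions with $\chi(v,j)=-\chi(j,v)$. The probe is \emph{$\chi$-bounded} if $\tau\le W(\ell,j)+\chi(v,j)$ for every sample $j$ of $\ell$.

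\begin{lemma}\label{lem:buckets}
Fix $\chi$ independently of the construction, and apply all $\chi$-bounded probes. There is a random variable $\cE$, with expectation bounded by~\eqref{eq:error}, such that
\begin{enumerate}
\item the open small buckets hold at most $2\eta|\cL||\cP|+\cE$ entries;
\item the sum of $|A|$ over the open big buckets, where $A$ is the type of the bucket, is at most $\frac2\mu(2\eta|\cL||\cP|+\cE)$;
\item for every set $Z$ of lines, the number of their entries in open buckets is at most $2\eta\sum_{\ell\in Z}\deg\ell+\cE$ in fine mode, and at most $\frac2\mu(2\eta|Z||\cP|+\cE)$ in coarse mode.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a pair $(A,v)$ that has buckets. For each sample $j$, let $c_j$ be the least cut greater than $\chi(v,j)$, or $\infty$ if there is none. Let $f^*=\min_jf_{j,c_j}$, which is a member of the chain. Call an entry \emph{low} if $W(\ell,v)<f^*(\ell)$.

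The floor of an open bucket is below $f^*$ on one line, and hence comes before $f^*$ in the chain. So all entries of an open bucket other than the top one are low. Also, if a big bucket is open, then $(A,v)$ has at least $\mu|A|$ low entries. We show that line $\ell$ has at most $2\eta\deg\ell+\cE_\ell$ low entries, where $\cE=\sum_\ell\cE_\ell$ has the required expectation. This gives (1), (2), and (3) in fine mode. In coarse mode, it also shows that type $A$ has at most $(2\eta|\cP|+\sum_{\ell\in A}\cE_\ell/|A|)/\mu$ open top buckets. Multiplying by $|Z\cap A|$ and summing gives the rest of (3).

Say that $v$ \emph{beats} $j$ in line $\ell$ if $W(\ell,v)-W(\ell,j)<\chi(v,j)$. A low entry either beats all samples of its line, or satisfies $\chi(v,j)\le W(\ell,v)-W(\ell,j)<c_j$ for some sample $j$. For fixed $v$ and $j$, the expected number of lines of the second kind is at most $1+|\cL|/q^2$, since the differences are distinct and the cuts are random. These entries contribute at most $q|\cP|+|\cL||\cP|/q$ to the expectation of $\cE$.

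For the first kind, fix $\ell$ and consider only the positions where it has entries. Let $X$ be the set of those that beat all but at most $\eta\deg\ell$ positions. No two positions beat each other, and none beats itself. So $|X|^2/2\le|X|\eta\deg\ell$, that is, $|X|\le2\eta\deg\ell$. Given that $\ell$ has $t$ samples, they are independent and uniform. So a position outside $X$ beats all of them with probability at most $e^{-\eta t}\le1/q$. We count these entries in $\cE_\ell$ as well.
\end{proof}

\subsection{Two Levels of Buckets}

Let $q=2^{\lceil(\log\log n)^2\rceil}$. The \emph{first level} applies the construction in coarse mode to the matrix edges, with tails as lines and heads as positions. A first-level bucket is a set of edges from vertices of one type $A$ to one head.

For each $A$, the \emph{second level} treats these buckets as lines and the vertices of $A$ as positions. The distinctness assumption holds by (G3), since buckets with the same head have no common tail. We apply the construction with parameter $q'=q^8$, once in coarse mode to the big buckets and once in fine mode to the small ones.

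The coarse second-level matrices have total area at most $2n^2$. The fine ones have at most $\mu n^2$ entries and total area at most $q^3n^2$. So the expected preprocessing time is $O(n^2)$. Summed over all matrices, the bound~\eqref{eq:error} is $n^2/\log^{\omega(1)}n$. We call such quantities \emph{negligible}. They remain so when multiplied by $p$ or $1/\mu$.

Every matrix edge is either loose at some level or lies in one bucket of each level. An operation starts with all buckets closed and opens some of them. An edge is \emph{revealed} at the start if it is loose, and otherwise when both of its buckets are open.

We find the revealed edges by the Four Russians method, in a form close to~\cite{FM}. During preprocessing, sort the non-loose edges of each first-level bucket by tail. Cut the list into tuples of at most $t$ edges, each within one of the consecutive blocks of $q'$ positions. Represent a tuple by the second-level buckets of its edges. A tuple is then determined by a second-level type, a block, and at most $t$ offsets and bucket numbers. So there are only $n^{1+o(1)}$ possible tuples, and each can be located in a table in time linear in its length.

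During an operation, each tuple keeps a list of its open members and a list of the open first-level buckets that use it. When a bucket of either level opens, it joins the appropriate list of each of its tuples and is paired with the other list. Each pair is a newly revealed edge. Apart from the revealed edges, opening a first-level bucket $\beta$ of type $A$ costs $O(|\beta|/t+|A|/q'+1)$. All second-level openings, and resetting the lists, cost $n^{1+o(1)}$ per operation.

\subsection{Passes and Listings}

We ignore all vertices outside the set $U$ of the operation. For $u,v\in U$, the threshold $\tau(u,v)$ gives a first-level probe $(u,v,\tau(u,v))$. It also gives a second-level probe $(\ell,u,\tau(u,v))$ for each line $\ell$ with head $v$. Our implementations open only buckets that these probes open.

\paragraph{Passes.} Let $\phi$ be the given feasible potential. Run Dijkstra's algorithm on the non-matrix and revealed edges, using a Fibonacci heap in which the key of $v$ is its tentative label minus $\phi(v)$. An edge revealed after its tail is settled is relaxed at once. In addition, give each closed bucket with floor $f$ a \emph{time}.
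\begin{itemize}
\item For a first-level bucket at an unsettled vertex $v$, it is the minimum of $D(u)+f(u)-\phi(v)$ over the settled vertices $u$ of its type.
\item For a second-level bucket at a settled vertex $u$, it is the minimum of $D(u)+f(\ell)-\phi(v)$ over the lines $\ell$ of its type whose head $v$ is unsettled.
\end{itemize}
All other times are infinite. At each step, take the smallest of all keys and times, and settle that vertex or open that bucket.

An unrevealed edge from a settled $u$ to an unsettled $v$ lies in a closed bucket whose time is at most $D(u)+w(u,v)-\phi(v)$. By feasibility of $\phi$, the value selected is therefore at most the final key of every unsettled vertex. So vertices are settled correctly. Moreover, a bucket is opened only if its floor is at most $D(v)-D(u)=\tau(u,v)$ for the pair that attains its time.

The smallest time is easy to maintain. Group the buckets by their type and by the sample in their floor, regarding a floor of $-\infty$ as having $c=-\infty$. Within a group, the smallest time is a sum of two independent minima, one over lines and one over buckets. We keep these in heaps of total size $n^{1+o(1)}$. Mirror passes use a second copy of the structure, built for the reversed graph.

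\paragraph{Listings.} Call an edge of the output a \emph{hit}. At both levels, scan in full every line that has a hit at one of its samples. A line with $d$ entries and $h$ hits is scanned with probability at most $th/d$. So this costs $O(t)$ per hit in expectation. Then open the buckets opened by the probes of the other lines. One minimum per type and sample identifies them in $n^{1+o(1)}$ time. Every hit is now scanned or revealed.

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
An operation handles each edge $O(1)$ times, which gives the $O(n^2)$ bound. Now fix a batch. We define one function $\chi$ for which all its first-level probes are bounded.

If $v$ and $j$ belong to the same pass or listing, let $\chi(v,j)=D(v)-D(j)$. If $j$ is a sample of a probing line $u$, then $\tau(u,j)\le w(u,j)$, because $D$ is feasible in a pass and $(u,j)$ is not a hit in a listing. So $\tau(u,v)\le w(u,j)+\chi(v,j)$.

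For any other pair, let $\Lambda(v,j)$ be the maximum of $\tau(u,v)-w(u,j)$ over the matrix edges $(u,j)$ with $u$ in the same pass or listing as $v$. It is $-\infty$ if there are none. By~\eqref{eq:compat}, $\Lambda(v,j)+\Lambda(j,v)\le0$. So we can choose $\chi(v,j)=-\chi(j,v)$ between $\Lambda(v,j)$ and $-\Lambda(j,v)$. All first-level probes are now $\chi$-bounded. Exchanging tails and heads gives such a function for the second level. Both depend only on the batch, so Lemma~\ref{lem:buckets} applies to every matrix.

The vertex sets of a batch are disjoint, so each bucket is opened at most once in the batch. In what follows, we omit terms of negligible expectation. By Lemma~\ref{lem:buckets}(1) and (2), the open small first-level buckets hold $O(\eta n^2)$ edges, and the open big ones have $\sum|A|=O(\eta n^2/\mu)$. Their tuples therefore cost $O(\eta n^2/(\mu t))=O(n^2/\log^{1.6}n)$. Finally, apply Lemma~\ref{lem:buckets}(3) to each second-level matrix, with $Z$ the set of its lines that are open as first-level buckets. The number of revealed edges is
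\[ O(\eta\cdot\eta n^2)+O\Big(\frac\eta\mu\cdot\frac{\eta n^2}\mu\Big)=O\Big(\frac{n^2}{\log^{1.4}n}\Big). \]
The scans cost $O(tn^2/p)$ in expectation. The loose edges and the $n^{1+o(1)}$ overhead are paid at most $p$ times and are negligible.
\end{proof}

\end{document}
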